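\documentclass{article}
\usepackage[scale=.7]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Periodicity and realization of Tian's $\alpha_k$-invariants\\ on Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

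\begin{document}

\maketitle

\begin{abstract}
Tian's stabilization conjecture predicts that the level $k$ log canonical thresholds $\alpha_k$ are eventually constant, and Jin disproved it on a polarized surface. We determine what holds in its place for Fano manifolds with an anticanonical divisor. The sequence $k/\alpha_k$ is eventually the sum of a linear and a periodic function, with the period and the starting level bounded in terms of the dimension. Conversely, every integer sequence of this form that obeys the trivial inequalities between levels $k$ and $jk$ occurs, up to a linear term, on a Fano manifold. Periodicity holds more generally for polarized klt pairs with $-(K_X+\Delta)-\alpha L$ ample, and can fail when this class is zero.
\end{abstract}

\section{Introduction}

In this article we describe the ways in which Tian's $\alpha_k$-invariants of a Fano manifold can fail to stabilize.

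Let $L$ be an ample line bundle on a projective manifold $X$. The invariant $\alpha_k=\alpha_k(L)$ is the least value of $k\lct(D)$ for $D\in|kL|$. As $k\to\infty$ it tends to $\alpha=\inf_k\alpha_k$, which by a theorem of Demailly \cite{CS} is the invariant in Tian's criterion for K\"ahler--Einstein metrics \cite{Tian87}. Tian raised the following, first for Fano manifolds with $L=-K_X$ \cite[Question 1]{Tian90} and later in general \cite[Conjecture 5.3]{Tian12}.

\begin{conjecture}\label{conj stable}
One has $\alpha_k=\alpha$ for all sufficiently large $k$.
\end{conjecture}

A weaker form is discussed in \cite{JR,Jin}.

\begin{conjecture}\label{conj monotone}
The sequence $\alpha_k$ is eventually monotone.
\end{conjecture}

Conjecture \ref{conj stable} holds for anticanonically polarized del Pezzo surfaces by work of Cheltsov \cite{Che}, and for toric manifolds by Jin--Rubinstein \cite{JR}. For Fano varieties with $\alpha(-K_X)\le1$, Birkar proved that $\alpha_k=\alpha$ when $k$ is sufficiently divisible \cite[Theorem 1.7]{Bir21}. For the remaining levels the general result is the estimate $\alpha_k=\alpha+O(1/k)$ of Blum--Jonsson \cite[Corollary 5.2]{BJ}, and Jin--Rubinstein--Tian ask for the asymptotics of $\alpha_k$ \cite[Problem 1.3]{JRT}.

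The work closest to ours is that of Jin \cite{Jin}, who disproved both conjectures. His example is a surface with a polarization $L\ne-K_X$, on which $k/\alpha_k$ equals $8k$ for even $k$ and $8k-1$ for odd $k$. It suggests studying the numbers
$$
\mu_k:=k/\alpha_k .
$$
Taking multiples of a divisor shows that
\begin{equation}\label{trivial}
\mu_{jk}\ge j\mu_k\qquad\text{for all }j,k\in\NN_+.
\end{equation}
Our main result is that Fano manifolds obey one further law, and that up to scaling and linear terms they obey no other.

\begin{theorem}\label{main}
Consider Fano manifolds $X$ with $|-K_X|\neq\emptyset$, polarized by $L=-K_X$.
\begin{enumerate}
\item[(a)] For every $n$ there is $N\in\NN_+$ such that every such $X$ of dimension $n$ satisfies
\begin{equation}\label{periodic}
\mu_{k+N}=\mu_k+\mu_N\qquad\text{for all }k\ge N.
\end{equation}
Moreover, only finitely many sequences $(\alpha_k)_{k\geq1}$ occur in dimension $n$.
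\item[(b)] Conversely, let $(m_k)_{k\ge1}$ be any sequence of integers that satisfies \eqref{trivial} and, for some $N$, \eqref{periodic}. Then for every sufficiently large integer $a$ there is such an $X$ with
$$
\alpha_k(-K_X)=\frac{k}{ak+m_k}\qquad\text{for all }k\ge1.
$$
\end{enumerate}
\end{theorem}

Part (a) says that $\alpha_k=\alpha/(1-\alpha c_k/k)$, where $c_k\ge0$ is periodic for $k\ge N$. This gives the form of the full asymptotic expansion of $\alpha_k$. A rational sequence satisfying \eqref{periodic} has bounded denominators. Hence a rational sequence $(m_k)$ satisfies \eqref{trivial} and \eqref{periodic} for some $N$ if and only if $\mu_k=ak+em_k$ for some $X$ as above and some $a,e\in\NN_+$.

The Fano case of the two conjectures was left open in \cite{Jin}. Part (b) shows that they fail there in every pattern that (a) and \eqref{trivial} allow.

\begin{corollary}\label{cor sets}
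A subset of $\NN_+$ equals $\{k:\alpha_k(-K_X)=\alpha(-K_X)\}$ for some Fano manifold with $|-K_X|\ne\emptyset$ if and only if it is nonempty, closed under taking multiples, and eventually periodic.
\end{corollary}

\begin{corollary}\label{cor test}
For $X$ and $N$ as in Theorem \ref{main}(a), each of Conjectures \ref{conj stable} and \ref{conj monotone} holds for $X$ if and only if $\alpha_{N+1}=\alpha_N$.
\end{corollary}

The periodicity comes from a statement about singular pairs with arbitrary polarizations. Its hypothesis cannot be relaxed from ample to nef.

\begin{theorem}\label{pairs}
Let $(X,\Delta)$ be a projective klt pair with rational boundary, let $L$ be an ample $\QQ$-Cartier Weil divisor, and let $\alpha=\alpha(X,\Delta;L)$.
\begin{enumerate}
\item[(a)] If $-(K_X+\Delta)-\alpha L$ is ample, then \eqref{periodic} holds for some $N$. In particular this applies to every klt Fano variety with $L=-K_X$ and $\alpha<1$.
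\item[(b)] There is a two-dimensional example with $-(K_X+\Delta)\sim_\QQ\alpha L$ and $\alpha_k=\alpha k^2/(k^2-1)$ for all odd $k\ge3$. It satisfies \eqref{periodic} for no $N$.
\end{enumerate}
\end{theorem}

The condition $|-K_X|\ne\emptyset$ in Theorem \ref{main} holds for every Fano manifold of dimension at most five \cite{HS}. The proof of (a) also covers all Fano manifolds with $\alpha<1$. It does not cover a Fano manifold having both $|-K_X|=\emptyset$ and $\alpha\ge1$, and we know of no such manifold. We also do not determine which denominators the $\mu_k$ can have.

Bounded complements were applied to the $\alpha$-invariant by Birkar \cite{Bir21}, and combined with invariance of log plurigenera by Blum--Liu--Xu \cite{BLX}. We use both ideas, as well as the ACC for complementary thresholds of Han--Liu--Shokurov \cite{HLS}. These tools concern $\QQ$-linear systems. The main new step in the proof of periodicity is Proposition \ref{dcc}, which controls the individual levels by turning $c_k$ into a coefficient of a Calabi--Yau pair.

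\bigskip
\noindent\textbf{Organization.}
In \S\ref{prelim} we collect the results that we quote. The manifolds of Theorem \ref{main}(b) are built in \S\ref{construction}, and their invariants are computed in \S\ref{computation}. Theorem \ref{pairs}(a) is proved in \S\ref{gap section} and \S\ref{dcc section}. In \S\ref{uniform} we make it uniform and deduce Theorem \ref{main}(a) and the corollaries. The example of Theorem \ref{pairs}(b) is in \S\ref{example}.

\section{Preliminaries}\label{prelim}

\subsection{Log canonical thresholds}

We work over $\CC$. Let $(X,\Delta)$ be a projective klt pair, and write $A(E)$ for the log discrepancy of a prime divisor $E$ over $X$. For an effective $\QQ$-Cartier divisor $D$ put
$$
\mu(D):=\frac1{\lct(X,\Delta;D)}=\max_E\frac{\ord_E(D)}{A(E)}.
$$
We say that $E$ \emph{computes} $\mu(D)$ if it attains the maximum. For a nonempty linear system put $\mu|M|:=\max_{D\in|M|}\mu(D)$. We freely use the following standard facts \cite{Kol,DK}: thresholds are constructible and lower semicontinuous in families; inversion of adjunction holds; and on a manifold with $\Delta=0$, $\mu(D)$ is at most the largest multiplicity of $D$.

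For an ample $\QQ$-Cartier Weil divisor $L$ and each $k$ with $|kL|\ne\emptyset$, set
$$
\mu_k:=\mu|kL|,\qquad \alpha_k:=k/\mu_k,\qquad \alpha:=\inf_k\alpha_k>0,\qquad c_k:=k/\alpha-\mu_k\ge0 .
$$
We call $c_k$ the \emph{defect}. Choose $r_0$ with $|rL|\ne\emptyset$ for all $r\ge r_0$. Then
\begin{equation}\label{limit}
\mu_k\ge\lfloor(k-r_0)/j\rfloor\,\mu_j\qquad\text{for }k\ge r_0\text{ and }|jL|\neq\emptyset,
\end{equation}
and therefore $\alpha_k\to\alpha$.

The next formula is known (see \cite[\S8]{KP}). We include a short proof.

\begin{lemma}\label{product}
If $|M_1|$ and $|M_2|$ are nonempty linear systems on projective manifolds $X_1$ and $X_2$, then $\mu|M_1\boxtimes M_2|=\max\{\mu|M_1|,\mu|M_2|\}$.
\end{lemma}
\begin{proof}
The inequality $\ge$ is clear. Let $c>0$ satisfy $c\,\mu|M_i|<1$ for $i=1,2$, and fix smooth metrics. By \cite[Theorem 0.2]{DK}, $\int_{X_1}|u|^{-2c}$ is locally bounded as a function of $u\in H^0(M_1)\setminus\{0\}$. It is thus at most a constant times $\|u\|^{-2c}$. Write a nonzero section as $s=\sum u_i\otimes v_i$, with the $u_i$ orthonormal and $v_1\ne0$. By Fubini's theorem, $\int|s|^{-2c}$ is at most a constant times $\int_{X_2}|v_1|^{-2c}<\infty$.
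\end{proof}

\subsection{Varieties of Fano type and complements}\label{FT}

A \emph{Calabi--Yau pair} is a projective lc pair $(Y,B)$, with $B$ an effective $\RR$-divisor, such that $K_Y+B\sim_\RR0$. An \emph{lc place} is a prime divisor over $Y$ of log discrepancy zero. A projective variety $Y$ is of \emph{Fano type} if it carries a klt boundary $B_*$ with $-(K_Y+B_*)$ ample.

A $\QQ$-factorial variety of Fano type is a Mori dream space \cite[Corollary 1.3.2]{BCHM}, \cite{HK}. Thus its pseudoeffective cone is generated by finitely many effective divisors, numerical and $\RR$-linear equivalence agree, and nef divisors are semiample. One can run a terminating MMP for any divisor, and only finitely many models and Mori fiber spaces arise. These models and their general fibers are again of Fano type.

Let $E$ be an lc place of a Calabi--Yau pair $(Y,B)$ with $Y$ of Fano type. Applying \cite[Corollary 1.4.3]{BCHM} to $(1-\delta)B+\delta B_*$ for small $\delta>0$ gives a birational morphism to $Y$ from a $\QQ$-factorial variety of Fano type, on which $E$ is a divisor and no other divisor is exceptional. We call it an \emph{extraction} of $E$.

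\begin{theorem}\label{quoted}
Fix $n$ and a finite set $I\subset[0,1]\cap\QQ$. Let $Y$ range over normal projective varieties of dimension at most $n$, $B$ over divisors with coefficients in $I$, and $H$ over nonzero reduced divisors having no component in common with $B$.
\begin{enumerate}
\item[(a)] \cite[Theorem 1.1]{HMX14} The numbers $\lct(Y,B;H)$, with $(Y,B)$ lc and $H$ $\QQ$-Cartier, contain no infinite strictly increasing sequence.
\item[(b)] \cite[Theorem 1.5]{HMX14} Neither do the numbers $t$ for which some $(Y,B+tH)$ is a Calabi--Yau pair.
\item[(c)] \cite[Theorem 1.7]{Bir19} There is $N_0=N_0(n,I)$ with the following property. If $Y$ is of Fano type, $(Y,B)$ is lc and $-(K_Y+B)$ is nef, then there is a Calabi--Yau pair $(Y,B^+)$ with $B^+\ge B$ and $N_0(K_Y+B^+)\sim0$.
\end{enumerate}
\end{theorem}

\subsection{Extension of sections}

\begin{theorem}\label{extension}
Let $\cW\to T$ be a smooth projective morphism to a smooth affine curve, and let $t\in T$.
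\begin{enumerate}
\item[(a)] Let $B$ be a rational boundary with $\lfloor B\rfloor=0$ that is big over $T$ and has simple normal crossings over $T$. If $p\in\NN_+$ and $pB$ is integral, then every section of $p(K_\cW+B)|_{\cW_t}$ extends to $\cW$.
\item[(b)] Let $M$ be a line bundle and $\Xi\ge0$ a $\QQ$-divisor not containing $\cW_t$, with $M-K_\cW-\Xi$ nef and big over $T$. Then every section of $M|_{\cW_t}\otimes\cJ(\Xi|_{\cW_t})$ extends to a section of $M$. Here $\cJ$ denotes the multiplier ideal.
\end{enumerate}
\end{theorem}

Part (a) is \cite[Theorem 1.8(1)]{HMX13} together with Grauert's theorem. Part (b) follows from the adjoint ideal sequence and Nadel vanishing \cite[Lectures 2 and 3]{Laz}.

\section{Construction of the Fano manifolds}\label{construction}

\subsection{The base}

Let $p\ge4$ and $q\ge p+3$. On $\PP^p\times\PP^q$, with coordinates $x_0,\dots,x_p$ and $y_0,\dots,y_q$, consider
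$$
f_i:=\sum_{j=0}^px_jy_{i+j},\qquad i=0,1,2.
$$
These forms do not involve $y_q$. For each $x\ne0$ they are linearly independent as forms in $y$. So $Z:=\{f_0=f_1=f_2=0\}$ is a smooth irreducible complete intersection of codimension three. Let
$$
Y=Y_{p,q}\subset\PP^p\times\PP^q\times\PP^2
$$
be the blow-up along $Z$, with exceptional divisor $G=Z\times\PP^2$. Write $[e,e',i]$ for the restriction of $\cO(e,e',i)$ to $Y$, and put $\zeta:=[0,0,1]$. A class with three positive entries is ample, and
\begin{equation}\label{KY}
G\sim[1,1,-1],\qquad -K_Y\sim[p-1,q-1,2].
\end{equation}

\subsection{Encoding the sequence}

Let $(m_k)$ and $N$ be as in Theorem \ref{main}(b), and put $m_0:=0$. The differences $m_{k+1}-m_k$ are eventually periodic. Hence there is an integer $C\ge2$ with $|m_k-m_l|\le C|k-l|$ for all $k,l\ge0$. Define
$$
\cP:=\{(r,r):1\le r<N\}\cup\{(N,s):N\le s<2N\}.
$$
For $(r,s)\in\cP$ let
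$$
\psi_{r,s}(k):=\max_{u,v\in\{0,\dots,2k\}}\big(um_r+vm_s-C|k-ur-vs|\big).
$$

\begin{lemma}\label{encoding}
For every $k\ge1$ we have $m_k=\max_{(r,s)\in\cP}\psi_{r,s}(k)$.
\end{lemma}
\begin{proof}
For $(r,s)\in\cP$ and $u,v\in\NN$ we claim that $um_r+vm_s\le m_{ur+vs}$. If $r=s$ or $v=0$, this is \eqref{trivial}. Otherwise $r=N$ and $vs\ge N$, so $m_{uN+vs}=um_N+m_{vs}\ge um_N+vm_s$. The choice of $C$ now gives $\psi_{r,s}(k)\le m_k$.

If $k<N$, equality is attained at $(r,s)=(k,k)$ and $(u,v)=(1,0)$. If $k\ge N$, write $k=uN+s$ with $N\le s<2N$, and take $r=N$ and $v=1$.
\end{proof}

\subsection{The projective bundles}

Put
$$
V_r:=[m_r-Cr,\;m_r+Cr,\;0],\qquad M:=[b+C,\;b-C,\;1],
$$
and for $(r,s)\in\cP$ put
$$
p:=1+b+m_r+m_s-C(r+s-1),\qquad q:=1+b+m_r+m_s+C(r+s-1).
$$
Here we fix the integer $b>0$ so large that, for all $(r,s)\in\cP$, we have $p\ge4$ and the entries of $M+uV_r+vV_s$ are positive for all real $u,v\in[0,2]$. Since $q-p\ge4$, the manifold $Y=Y_{p,q}$ is defined. By \eqref{KY},
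\begin{equation}\label{KY split}
-K_Y\sim M+V_r+V_s+\zeta .
\end{equation}
For an integer $d\ge2$ define
$$
X_{r,s}:=\PP\big(\cO\oplus\cO(V_r)\big)\times_Y\PP\big(\cO\oplus\cO(V_s)\big)\times_Y\PP\big(\cO^{\oplus(d-1)}\oplus\cO(\zeta)\big),
$$
where $\PP=\operatorname{Proj}\operatorname{Sym}$. Let $\xi_1,\xi_2,\xi_3$ be the tautological classes.

\begin{proposition}\label{fano}
The manifold $X_{r,s}$ is Fano and has an anticanonical divisor. The direct image of $\cO(-kK_{X_{r,s}})$ on $Y$ is a direct sum of line bundles, indexed by the monomials of multidegree $(2k,2k,dk)$ in the fiber coordinates. The classes of these line bundles are
\begin{equation}\label{summands}
kM+uV_r+vV_s+w\zeta,\qquad 0\le u,v\le2k,\quad 0\le w\le dk .
\end{equation}
\end{proposition}
\begin{proof}
The formula for the canonical class of a projective bundle and \eqref{KY split} give
$$
-K_{X_{r,s}}\sim2\xi_1+2\xi_2+d\xi_3+M,
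$$
and hence the direct image. For $k=1$ all the classes \eqref{summands} are ample and effective, so the direct image is an ample vector bundle with a nonzero section. The relative Segre--Veronese map embeds $X_{r,s}$ in its projectivization, and pulls the tautological class back to $-K_{X_{r,s}}$.
\end{proof}

\section{The computation of \texorpdfstring{$\alpha_k$}{alpha k} on these manifolds}\label{computation}

We begin on the base $Y=Y_{p,q}$. Let $\deg Z$ be the degree of $Z$ in the Segre embedding.

\begin{lemma}\label{base}
For all integers $e,e',i\ge0$,
$$
i+\min\{e,e'\}\le\mu\big|[e,e',i]\big|\le\max\big\{i+\min\{e,e'\},\ (e+e')\deg Z\big\}.
$$
\end{lemma}
\begin{proof}
With $j=\min\{e,e'\}$ we have $[e,e',i]\sim jG+(i+j)\zeta+[e-j,e'-j,0]$. So some member contains the preimage of a line of $\PP^2$ with multiplicity $i+j$. This gives the lower bound.

For the upper bound we first show that it suffices to bound the thresholds of all members at points of $G$. Consider the automorphisms of $\PP^q$ that add a linear form in $y_0,\dots,y_{q-1}$ to $y_q$, and the automorphisms
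$$
g_\tau:[y_0:\dots:y_q]\mapsto[\tau y_0:\dots:\tau y_{q-1}:y_q],\qquad\tau\in\CC^*.
$$
They multiply $(f_0,f_1,f_2)$ by a scalar, so they lift to $Y$ and preserve each class $[e,e',i]$. Let $D$ be a member and $P\in Y$ a point. Using the first kind of automorphism we may assume $y_q(P)\neq0$. As $\tau\to0$, the point $g_\tau P$ tends to a point $P_0$ with $y=[0:\dots:0:1]$, and thus $P_0\in G$. The divisor $g_\tau D$ tends to a member $D_0$. By semicontinuity, $\lct_{P_0}(D_0)\le\lct_P(D)$.

Now write $D_0=jG+D'$ with $G\not\subset D'$. The effective divisor $D'|_G$ on $Z\times\PP^2$ has class $\cO_Z(e-j,e'-j)\boxtimes\cO(i+j)$. The fibers of both projections of $Z$ are linear spaces of positive dimension. Intersecting with general lines in them gives $j\le\min\{e,e'\}$. The multiplicities of a member of $|\cO_Z(e-j,e'-j)|$ are bounded by its degree, which is at most $(e+e')\deg Z$. So Lemma \ref{product} gives
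$$
\mu(D'|_G)\le\max\{(e+e')\deg Z,\ i+j\}.
$$
Let $\lambda>0$ satisfy $\lambda j\le1$ and $\lambda\mu(D'|_G)\le1$. By inversion of adjunction, $(Y,G+\lambda D')$ is lc near $G$. Hence so is $(Y,\lambda D_0)$, and the upper bound follows.
\end{proof}

\begin{proposition}\label{block}
If $d\ge2(b+2|m_r|+2|m_s|)\deg Z$, then for all $k\ge1$,
$$
\mu|-kK_{X_{r,s}}|=(d+b+1)k+\psi_{r,s}(k).
$$
\end{proposition}
\begin{proof}
A torus acts on $X_{r,s}$ by scaling the fiber coordinates. Every effective divisor is linearly equivalent to a torus-invariant one whose threshold is no larger \cite[Proposition 2.6]{Sus}; the same reduction is used in \cite{Jin}. An invariant member $D$ of $|-kK_{X_{r,s}}|$ is the divisor of a monomial in the fiber coordinates plus the pull-back of a divisor $D_Y$ in the corresponding class \eqref{summands}. Since $X_{r,s}\to Y$ is locally a product and the exponents of the monomial are at most $dk$,
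$$
\mu(D_Y)\le\mu(D)\le\max\{dk,\mu(D_Y)\}.
$$
The class of $D_Y$ is $[e,e',k+w]$, where $e$ and $e'$ are the two positive integers
$$
kb+um_r+vm_s\pm C(k-ur-vs).
$$
The assumption on $d$ gives $(e+e')\deg Z\le dk$. By Lemma \ref{base},
$$
\mu(D)\le(d+1)k+\min\{e,e'\}=(d+b+1)k+um_r+vm_s-C|k-ur-vs|,
$$
with equality for $w=dk$ and a suitable $D_Y$. It remains to maximize over $u$ and $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
For large $a$, the integer $d:=a-b-1$ satisfies the assumption of Proposition \ref{block} for all $(r,s)\in\cP$. By Proposition \ref{fano}, $X:=\prod_{(r,s)\in\cP}X_{r,s}$ is a Fano manifold with $|-K_X|\ne\emptyset$. Lemmas \ref{product} and \ref{encoding} give $\mu|-kK_X|=ak+m_k$ for all $k\ge1$.
\end{proof}

\section{Divisors computing \texorpdfstring{$\alpha_k$}{alpha k} for large \texorpdfstring{$k$}{k}}\label{gap section}

In this section we show that, for large $k$, a divisor computing $\alpha_k$ also computes $\alpha$. The tool is a form of the ACC for complementary thresholds \cite[Theorem 8.20]{HLS}. We give the argument for the version we need.

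\begin{lemma}\label{gap}
Fix $n$, a finite set $I\subset[0,1]\cap\QQ$ containing $1$, and a real number $\beta\in(0,1)$. There is a rational $\eps\in(0,\beta)$ with the following property. Let $Y$ be of Fano type and of dimension at most $n$, let $B$ have coefficients in $I$, and let $H$ be reduced with no component in common with $B$. If $E$ is an lc place of a Calabi--Yau pair $(Y,B')$ with $B'\ge B+(\beta-\eps)H$, then $E$ is an lc place of a Calabi--Yau pair $(Y,B^+)$ with $B^+\ge B+\beta H$.

If $\beta$ is rational, one can arrange $N_0(K_Y+B^+)\sim0$ with $N_0$ depending only on $n,I,\beta$.
\end{lemma}
\begin{proof}
Choose $\eps$ so that $[\beta-\eps,\beta)$ contains none of the numbers in Theorem \ref{quoted}(a),(b). Replace $Y$ by an extraction of $E$, and $B'$ by its crepant pull-back. Replace $B$ and $H$ by their strict transforms, with the coefficient of $E$ reset to $1$ in $B$ and to $0$ in $H$. It suffices to find $B^+\ge B+\beta H$ in this situation, since we can then push it forward.

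Run an MMP for $-(K_Y+B+\beta H)$, ending with $Y_1$, and denote push-forwards by the subscript $1$. The pair $(Y_1,B'_1)$ is Calabi--Yau, so $(Y_1,B_1+(\beta-\eps)H_1)$ is lc. By the choice of $\eps$, so is $(Y_1,B_1+\beta H_1)$.

Suppose that the MMP ends with a Mori fiber space. On a general curve in a general fiber, $K_{Y_1}+B_1+tH_1$ has positive degree for $t=\beta$. It has nonpositive degree for $t=\beta-\eps$, because $B'_1\geq B_1+(\beta-\eps)H_1$. So for some $t\in[\beta-\eps,\beta)$ the boundary $B_1+tH_1$ restricts to a Calabi--Yau boundary on a general fiber, on which $H_1$ is nonzero. This contradicts the choice of $\eps$.

Thus $-(K_{Y_1}+B_1+\beta H_1)$ is nef, hence semiample, and there is a Calabi--Yau pair $(Y_1,B_1^+)$ with $B_1^+\ge B_1+\beta H_1$. For rational $\beta$ we take the one given by Theorem \ref{quoted}(c). On a common resolution, the pull-back of $K_Y+B+\beta H$ is at most that of $K_{Y_1}+B_1+\beta H_1$, since we ran an MMP for its negative. The crepant transform $B^+$ of $B_1^+$ on $Y$ therefore satisfies $B^+\ge B+\beta H$.
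\end{proof}

For the rest of this section and the next, let $(X,\Delta)$ and $L$ be as in Theorem \ref{pairs}(a), with $n=\dim X$. Note that $X$ is of Fano type. Fix a rational $\alpha'>\alpha$ such that
$$
P:=-(K_X+\Delta)-\alpha'L
$$
is ample. Fix an integer $\kappa>\max\{1,\alpha'\}$ such that $\kappa\Delta$ and $\kappa\alpha'$ are integral and $\kappa P$ and $\kappa L$ are very ample. Let $I$ consist of $1$, $1/\kappa$ and the coefficients of $\Delta$. Put
$$
\beta:=(\alpha'-\alpha)/\kappa,
$$
and take $\eps$ from Lemma \ref{gap}. Call $k$ \emph{good} if $|kL|\ne\emptyset$ and $\alpha_k\le\alpha+\kappa\eps$. All large $k$ are good.

\begin{proposition}\label{same divisor}
The number $\alpha$ is rational, and there is $\ell\in\NN_+$, depending only on $n,I,\alpha,\alpha',\kappa$, with the following property. Let $k$ be good, let $D\in|kL|$ satisfy $\mu(D)=\mu_k$, and let $E$ compute $\mu(D)$. Then there is a $\QQ$-divisor $\Gamma$ with
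\begin{equation}\label{Gamma}
(\ell/\alpha)\Gamma\in|\ell L|,\qquad\ord_E(\Gamma)=A(E).
\end{equation}
Consequently $c_\ell=0$, and $c_{k+\ell}\le c_k$ for every good $k$.
\end{proposition}
\begin{proof}
Take general members $\Theta\in|\kappa P|$ and $H\in|\kappa L|$. Then $E$ is an lc place of the Calabi--Yau pair
$$
\Big(X,\ \Delta+\frac1\kappa\Theta+\frac{\alpha'-\alpha_k}{\kappa}H+\frac{\alpha_k}kD\Big),
$$
in which the coefficient of $H$ is at least $\beta-\eps$. By Lemma \ref{gap}, $E$ is an lc place of a Calabi--Yau pair $(X,\Delta+\frac1\kappa\Theta+\beta H+\Gamma)$ with $\Gamma\ge0$. Then $\Gamma\sim_\RR\alpha L$. Also $\ord_E(\Gamma)=A(E)$, since $\Theta$ and $H$ do not contain the center of $E$.

Let $\pi:Y\to X$ be an extraction of $E$, and let $\tau$ be the largest number with $\pi^*L-\tau E$ pseudoeffective. By \S\ref{FT}, $\tau$ is rational and $\pi^*L-\tau E$ is $\QQ$-linearly equivalent to an effective divisor. The definition of $\alpha$ gives $\tau\le A(E)/\alpha$, and $\Gamma$ gives the reverse inequality. Hence
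\begin{equation}\label{tau}
\tau=A(E)/\alpha,
\end{equation}
and $\alpha$ and $\beta$ are rational.

We may therefore choose $\Gamma$ using the last assertion of Lemma \ref{gap}. Replace $N_0$ by a multiple so that $N_0/\kappa$ and $N_0\beta$ are integers. Then $\ell:=N_0\alpha$ is an integer and $N_0\Gamma\in|\ell L|$, which proves \eqref{Gamma}. Evaluating $\ord_E/A(E)$ on $N_0\Gamma$ and on $D+N_0\Gamma$ gives $\mu_\ell\ge\ell/\alpha$ and $\mu_{k+\ell}\ge\mu_k+\ell/\alpha$.
\end{proof}

\section{Periodicity of the defect}\label{dcc section}

By Proposition \ref{same divisor} the defect is eventually nonincreasing on each residue class modulo $\ell$. We have no bound on $A(E)$, and so none on the denominators of the $c_k$. The following proposition takes the place of such a bound.

\begin{proposition}\label{dcc}
The set $\{c_k:k\text{ good}\}$ contains no infinite strictly decreasing sequence.
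\end{proposition}
\begin{proof}
Fix a rational $\bar c>0$ and put $t_0:=\kappa\eps/(\alpha\bar c)$. We will show that for each good $k$ with $c_k\le\bar c$, the number
$$
\beta-t_0\alpha c_k/\kappa
$$
is among those in Theorem \ref{quoted}(b), for the finite coefficient set $((I\cup\{0\})+t_0\NN)\cap[0,1]$. The proposition follows from this.

\smallskip\noindent\emph{Step 1: a family of divisors on $X$.}
Take $D,E,\Gamma$ as in Proposition \ref{same divisor}. The pair $(X,\Delta+\Gamma)$ is lc by the definition of $\alpha$. Choose new members $\Theta\in|\kappa P|$ and $H\in|\kappa L|$, general with respect to $D,E,\Gamma$. In particular $(X,\Delta+\Gamma+\Theta+H)$ is lc. For rational $t\ge0$ put
$$
B_t:=\Delta+\frac1\kappa\Theta+\Big(\beta-\frac{t\alpha c_k}\kappa\Big)H+(1-t\mu_k)\Gamma+tD .
$$
This divisor need not be effective. Since $D-\mu_k\Gamma\sim_\QQ\alpha c_kL$, we have $K_X+B_t\sim_\QQ0$. Let $A_t$ denote log discrepancy with respect to $(X,B_t)$; it is an affine function of $t$.

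The pair $(X,B_0)$ is Calabi--Yau. If $Q$ is one of its lc places, then $\ord_Q\Theta=\ord_QH=0$, because $1/\kappa<1$ and $\beta<1$. Hence $\ord_Q\Gamma=A(Q)$. This shows that
\begin{equation}\label{sign}
A_0(Q)=0\quad\Longrightarrow\quad A_t(Q)=t\big(\mu_kA(Q)-\ord_QD\big)\ge0\quad\text{for all }t\ge0.
\end{equation}
In particular $A_t(E)=0$ for all $t$.

\smallskip\noindent\emph{Step 2: removing $\Gamma$.}
Let $\pi:Y\to X$ be an extraction of $E$, and put $\Gamma_Y:=\pi^*\Gamma-A(E)E\ge0$. By \eqref{tau}, $\Gamma_Y-\delta E$ is not pseudoeffective for any $\delta>0$, so an MMP for it ends with a Mori fiber space. As there are only finitely many of these, a single one, $Y_1\to U$, occurs for a sequence $\delta\to0$. The transform of $\Gamma_Y$ then has nonpositive degree on the contracted ray. Being effective, it does not meet a general fiber $F$ of $Y_1\to U$.

Let $B_{t,F}$ be the restriction to $F$ of the crepant transform of $B_t$ on $Y_1$. The coefficient of $E$ in that transform is $1$ for all $t$, and the other components of $\Gamma$ have disappeared from $F$. Therefore
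$$
B_{t,F}=B_F+tD_F+\Big(\beta-\frac{t\alpha c_k}\kappa\Big)H_F,\qquad K_F+B_{t,F}\sim_\QQ0 .
$$
Here $B_F$ comes from $E$, $\Delta$ and $\Theta$, and has coefficients in $I$. The divisor $D_F$ comes from the components of $D$ other than $E$, and is effective and integral. The divisor $H_F$ is reduced and has no component in common with $B_F+D_F$. It is nonzero because the strict transform of $H$ on $Y$ is the big divisor $\pi^*H$. For $0\le t\le t_0$ we have
\begin{equation}\label{room}
B_{t,F}\ge B_F+(\beta-\eps)H_F\ge0 .
\end{equation}

\smallskip\noindent\emph{Step 3: the pair $(F,B_{t_0,F})$ is lc.}
Take a common log resolution $W$ of $X$, $Y_1$ and all the divisors above. Its general fiber $W_F$ over $U$ is a log resolution of $F$. So $(F,B_{t,F})$ is lc if and only if $A_t(Q)\ge0$ for each of the finitely many components $Q$ of the normal crossing divisor on $W$ that dominate $U$.

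This holds for $t=0$. Suppose that it fails for $t=t_0$, and let $t_1\in[0,t_0)$ be the largest value for which it holds. Then $t_1$ is rational, and one of these components $Q$ has $A_{t_1}(Q)=0$ and $A_t(Q)<0$ for $t>t_1$. By \eqref{sign}, $A_0(Q)>0$.

A component $Q_F$ of $Q\cap W_F$ is an lc place of the Calabi--Yau pair $(F,B_{t_1,F})$, and $F$ is of Fano type. By \eqref{room} and Lemma \ref{gap}, $Q_F$ is an lc place of a Calabi--Yau pair $(F,B^+)$ with
$$
B^+\ge B_F+\beta H_F=B_{0,F}.
$$
The difference $B^+-B_{0,F}$ is effective and numerically trivial, hence zero. This gives $A_0(Q)=0$, a contradiction.

Thus $(F,B_{t_0,F})$ is a Calabi--Yau pair. The coefficients of $B_F+t_0D_F$ lie in the finite set named at the start, and the coefficient of $H_F$ is $\beta-t_0\alpha c_k/\kappa$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pairs}(a)]
By Propositions \ref{same divisor} and \ref{dcc}, $c_{k+\ell}=c_k$ for all large $k$. Let $N$ be a large multiple of $\ell$. Then $c_{k+N}=c_k$ for $k\ge N$, and $c_N=0$ because $c_\ell=0$. Together these give \eqref{periodic}.
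\end{proof}

\section{Uniformity in a fixed dimension}\label{uniform}

In this section $X$ is a Fano manifold and $L=-K_X$. Fix a rational $\alpha\in(0,1)$ and $\ell\in\NN_+$. A \emph{marking} of $X$ is a $\QQ$-divisor $\Gamma$ with $(\ell/\alpha)\Gamma\in|\ell L|$ and $\lct(\Gamma)=1$. When $|kL|\neq\emptyset$, set
$$
\nu_k(X,\Gamma):=\sup\Big\{\frac{\ord_E(D)}{A(E)}\ :\ D\in|kL|,\ E\text{ an lc place of }(X,\Gamma)\Big\}.
$$
A \emph{fiberwise log resolution} of a family is a log resolution that restricts to one on every fiber, and whose strata are smooth over the base with irreducible fibers. Blum--Liu--Xu show that asymptotic invariants of lc places are constant in such families \cite{BLX}. We need the same at every level $k$.

\begin{lemma}\label{constant}
Let $(\cX,\Gamma)\to T$ be a family of marked Fano manifolds over a smooth irreducible base, admitting a fiberwise log resolution. Then $\nu_k(\cX_t,\Gamma_t)$ does not depend on $t\in T$.
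\end{lemma}
\begin{proof}
We may assume that $T$ is a smooth curve. Fix $t\in T$, an lc place $E$ of $(\cX_t,\Gamma_t)$, and $D\in|kL_t|$, and put $j:=\ord_ED$. The divisor $E$ is obtained from the log resolution of the fiber by repeatedly blowing up strata. The same blow-ups in the family give a fiberwise log resolution $\pi:\cW\to\cX$ and a prime divisor $\cE$ with $\cE_t=E$. Every fiber of $\cE$ is an lc place, with the same value of $A$.

Put $M:=k\pi^*L-j\cE$, and let $\sigma$ be the section of $M|_{\cW_t}$ given by $D$. It suffices to extend $\sigma$ over an affine neighborhood of $t$. Indeed, semicontinuity then gives a nonzero section of $M$ on every fiber, so $\nu_k\ge j/A(E)$ on every fiber. We shrink $T$ around $t$ as needed.

For a small rational $\delta>0$ write
$$
K_\cW+\Psi=\pi^*\big(K_\cX+(1-\delta)\Gamma\big)+\Phi,
$$
where $\Psi,\Phi\ge0$ have no common component, $\Phi$ is exceptional, and $\lfloor\Psi\rfloor=0$. The coefficient of $\cE$ in $\Psi$ is $1-\delta A(E)>0$. Choose a rational $\eta\in(0,1)$ with $\Psi':=\Psi-\eta j\cE\ge0$. With $\rho:=1-(1-\delta)\alpha+\eta k>0$, we have
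\begin{equation}\label{adjoint}
K_\cW+\Psi'+\rho\,\pi^*L\sim_\QQ\eta M+\Phi .
\end{equation}
Since $\Phi$ is exceptional and does not contain $\cE$, adding an effective divisor supported on $\Phi$ to a positive multiple of $M$ does not change its sections on $\cW$.

Represent $\rho\,\pi^*L$ by a general divisor with small coefficients, and apply Theorem \ref{extension}(a) to \eqref{adjoint}. It follows that, for sufficiently divisible $p$, the power $\sigma^p$ extends to a section of $pM$. Let $\Sigma$ be the divisor of this section, and put
$$
\Xi:=\frac{1-\eta}p\Sigma+\Psi'+\lceil\Phi\rceil-\Phi .
$$
By \eqref{adjoint}, $M+\lceil\Phi\rceil-K_\cW-\Xi\sim_\QQ\rho\,\pi^*L$, which is nef and big over $T$. The divisor $\Xi|_{\cW_t}$ is at most $\Div\sigma$ plus a klt boundary, so $\cJ(\Xi|_{\cW_t})\supset\cO(-\Div\sigma)$. By Theorem \ref{extension}(b), $\sigma$ extends as a section of $M+\lceil\Phi\rceil$, and hence as a section of $M$.
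\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
If $|-K_X|\ne\emptyset$, then $\alpha\le\alpha_k\le\alpha_1\le1$. So either $\mu_k=k$ for all $k$, or $\alpha<1$. We treat all Fano $n$-folds with $\alpha<1$.

Fano $n$-folds form a bounded family \cite{KMM}, and $\min\{\alpha,1\}$ is constructible in families \cite[Theorem 1.1]{BLX}. We may therefore fix the value of $\alpha$. In \S\ref{gap section} take $\alpha'=(1+\alpha)/2$. By boundedness, $\kappa$ and the integer $r_0$ of \eqref{limit} can be chosen independently of $X$. The same is then true of $\eps$ and $\ell$. By \eqref{limit} with $j=\ell$, there is $k_1$, independent of $X$, such that all $k\ge k_1$ are good. Proposition \ref{same divisor} gives
$$
\mu_k=\max_{\Gamma\text{ a marking of }X}\nu_k(X,\Gamma)\qquad\text{for }k\ge k_1 .
$$

Marked Fano $n$-folds are bounded. After stratification and \'etale base change, they are the fibers of finitely many families as in Lemma \ref{constant}. So there are finitely many sequences $(\nu_k)_{k\ge k_1}$, and hence finitely many sequences $(\mu_k)_{k\ge k_1}$. For each $k<k_1$, constructibility of thresholds shows that $\mu_k$ takes finitely many values. Thus only finitely many sequences occur.

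Each of them satisfies \eqref{periodic} for some $N$ by Theorem \ref{pairs}(a), and then also for every multiple of $N$. A common multiple works for all of them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor sets}]
By \eqref{periodic}, $\alpha_{jN}=\alpha_N$ for all $j$. Hence $c_N=0$, and $c_k$ has period $N$ for $k\ge N$. Together with \eqref{trivial}, this shows that the three conditions are necessary.

Conversely, given such a set, let $m_k=0$ on it and $m_k=-1$ off it. This sequence satisfies \eqref{trivial}. It satisfies \eqref{periodic} when $N$ is a large element of the set divisible by the period. Theorem \ref{main}(b) gives a manifold with $\alpha=1/a$, and with $\alpha_k=1/a$ exactly when $m_k=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor test}]
Since $\alpha_{jN}=\alpha$ for all $j$, the sequence is eventually monotone if and only if it is eventually constant. In that case $c_{N+1}=0$ by periodicity. Conversely, if $c_{N+1}=0$, then $c_{j(N+1)}=0$ for all $j$ by \eqref{trivial}. These levels meet every residue class modulo $N$, so $c_k=0$ for all $k\ge N$.
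\end{proof}

\section{A surface on which periodicity fails}\label{example}

In this section we prove Theorem \ref{pairs}(b). Let $t,x,y,w$ have weights $1,2,3,4$, and put
$$
S:=\{y^2=x^3+x^2t^2+wt^2\}\subset\PP(1,2,3,4),\qquad L:=\cO_S(1).
$$
The surface $S$ is smooth away from $[0:0:0:1]$. There it is a cyclic quotient of an $A_2$ singularity, so $S$ is klt and $\QQ$-factorial. We have $-K_S\sim4L$ and $L^2=1/4$. The curve $R:=\{w=0\}\in|4L|$ lies in the smooth locus and satisfies $L\cdot R=1$. It is an irreducible Weierstrass cubic with one node $o=[1:0:0:0]$. Choose analytic coordinates $u,v$ at $o$ with $R=\{uv=0\}$.

Fix a rational $\theta>0$ with $5\theta<\min\{1,\alpha(S,0;L)\}$, and put $\Delta:=(1-\theta)R$. Then $(S,\Delta)$ is klt and $-(K_S+\Delta)\sim_\QQ4\theta L$. Define $g(0):=0$ and, for $k\geq1$,
$$
g(k):=\frac{\lfloor k^2/4\rfloor}k=\begin{cases}k/4,&k\text{ even},\\ k/4-1/(4k),&k\text{ odd}.\end{cases}
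$$

\begin{proposition}\label{surface}
For $(S,\Delta)$ and $L$ we have $\mu_k=g(k)/\theta$ for all $k\ge2$.
\end{proposition}
\begin{proof}
The monomial divisor with coprime weights $(a_1,a_2)$ in $u,v$ has log discrepancy $\theta(a_1+a_2)$ for $(S,\Delta)$.

\smallskip\noindent\emph{Lower bound.}
For even $k$, use the section $x^{k/2}$ and the weights $(1,1)$. Let $k=2h+1\ge3$. The graded ring of $R$ has dimension $i$ in each degree $i\ge1$, so
$$
h^0(S,kL)\ge k+(k-4)+(k-8)+\dots=\tfrac12(h+1)(h+2),
$$
where the sum runs over the positive terms. The right side is the number of monomials in $u,v$ of degree at most $h$. Hence some nonzero section has an expansion at $o$ containing none of these monomials, except possibly $u^h$. Its order for the weights $(h+1,h)$ is at least $h(h+1)$. So $\mu_k\ge h(h+1)/(\theta k)=g(k)/\theta$.

\smallskip\noindent\emph{Upper bound.}
Let $D\in|kL|$ and $\lambda:=\theta/g(k)$. We show that $(S,\Delta+\lambda D)$ is lc. Since $\lambda k<5\theta$, this holds away from $R$. Write $D=jR+D'$ with $R\not\subset D'$, and put $k':=k-4j=D'\cdot R$. From the formula for $g$ we get $j+g(k')\le g(k)$. Thus
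$$
\Delta+\lambda D=(1-\gamma)R+\lambda D',\qquad\gamma:=\theta-\lambda j\ge\lambda g(k')\ge0 .
$$

Blow up $o$, and then nodes of the reduced total transform $\widetilde R$ of $R$, until the strict transform $\widetilde D$ of $D'$ passes through no node. Each exceptional divisor $E$ is monomial, say with weights $(a_1,a_2)$. If $o\notin D'$, then $\ord_ED'=0$. Otherwise the equation of $D'$ contains monomials $u^{i_1}$ and $v^{i_2}$ with $i_1,i_2\geq1$ and $i_1+i_2\le k'$, so
$$
\ord_ED'\le\min\{i_1a_1,i_2a_2\}\le\frac{i_1i_2}{i_1+i_2}(a_1+a_2)\le g(k')(a_1+a_2).
$$
In both cases the log discrepancy $\gamma(a_1+a_2)-\lambda\ord_ED'$ is nonnegative. So the crepant pull-back of $\Delta+\lambda D$ is at most $\widetilde R+\lambda\widetilde D$. Finally, $\widetilde D$ meets $\widetilde R$ only at smooth points, and $\widetilde D\cdot\widetilde R\le k'<1/\lambda$. By inversion of adjunction the pair is lc near $\widetilde R$.
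\end{proof}

\begin{proof}[Proof of Theorem \ref{pairs}(b)]
By Proposition \ref{surface}, $\alpha_k=4\theta$ for even $k$, and $\alpha_k=4\theta k^2/(k^2-1)$ for odd $k\ge3$. Hence $\alpha=4\theta$ and $-(K_S+\Delta)\sim_\QQ\alpha L$. For odd $k\geq3$ the defect is $c_k=1/(\alpha k)$. It takes infinitely many values, so \eqref{periodic} fails for every $N$.
\end{proof}

\end{document}
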